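# The sharp existence theorem for gravitating vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when the Kähler–Yang–Mills–Higgs equations with group U(1) and fibre $\mathbb C^k$ have a solution on a compact Riemann surface, for every genus, area and positive coupling constant. The answer involves a new numerical obstruction, which is present in every genus. We also prove the Matsushima–Lichnerowicz theorem for the general equations without any assumption on the first Betti number.

## 1. Introduction

Let $\Sigma$ be a compact connected Riemann surface of genus $g$, and put $\chi=2-2g$. Let $L$ be a holomorphic line bundle of degree $N>0$, and let $0\ne\phi=(\phi_1,\dots,\phi_k)\in H^0(\Sigma,L)^{\oplus k}$. Fix $\alpha,\tau,V>0$. We seek a Kähler form $\omega$ of area $V$ and a Hermitian metric $h$ on $L$ such that

$$
i\Lambda_\omega F_h+\tfrac12(|\phi|_h^2-\tau)=0,\qquad S_\omega+\alpha(\Delta_\omega+\tau)(|\phi|_h^2-\tau)=c. \tag{1}
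$$

Here $S_\omega$ is the Gauss curvature and $\Delta_\omega=2i\Lambda_\omega\bar\partial\partial$ is the non-negative Laplacian. Integration gives $c=2\pi(\chi-2\alpha\tau N)/V$. These are the Kähler–Yang–Mills–Higgs equations of Álvarez-Cónsul, Garcia-Fernandez and García-Prada [1] for U(1) acting on $\mathbb C^k$. For $k=1$ they are the gravitating vortex equations of [2].

Let $D$ be the divisor of common zeros of the $\phi_j$. Let $m$ be its largest multiplicity, with $m=0$ if $D=0$. Call $\phi$ *stable* if $\chi m<N$, which is automatic for $g\ge1$. Call $\phi$ *strictly polystable* if $g=0$ and $D=\frac N2(p+p')$ with $p\neq p'$. For $g=0$ these are the usual GIT notions.

### Previous results

The paper [1] proves existence for sufficiently small $\alpha$, when the Higgs pair is simple and stable and the base has a constant scalar curvature metric with no Hamiltonian Killing fields (Theorem 5.2). It also proves that a solution forces the automorphism algebra to be reductive, provided $b_1=0$ (Theorem 3.6). From this it deduces non-existence on $\mathbb P^1$ when $\phi$ has a single zero (Theorem 5.4).

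For (1) with $k=1$, under the necessary condition $\tau V>4\pi N$, the best results known to us are the following.

* If $g=0$, $\phi$ is polystable and $\alpha\tau N\le1$, a solution exists (Garcia-Fernandez–Pingali–Yao [4], extending Yang [8]).
* If $g\geq2$, $V=2\pi$ and $\alpha\tau(\tau-2N)\le 2g-2$, a solution exists (Álvarez-Cónsul–Garcia-Fernandez–García-Prada–Pingali [3]).
* The same four authors and Yao [5] prove existence when $g\ge1$, $2\alpha\tau m<1$ and $\alpha\tau(\frac{8\pi N}\tau-V)<\frac{2g-2}N(V-\frac{4\pi N}\tau)$. They also prove that polystability is necessary for $g=0$, and that solutions are unique if $g\ge1$ or $\phi$ has at least three zeros.

The survey [6, §3] poses the problem of finding the largest $\alpha$ for which solutions exist.

### New results

**Theorem A.** *Equations (1) have a smooth solution of area $V$ if and only if the following three conditions hold:*

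(i) $\tau V>4\pi N$;

(ii) *$\phi$ is stable or strictly polystable;*

(iii) *either $2\alpha\tau m\le1$, or*
$$V\,(2\alpha\tau m-1)^2<8\pi\alpha m^2\,(2\alpha\tau N-\chi).$$

*In the stable case the solution is unique.*

Put $t=4\pi N/(\tau V)$. Given (i) and (ii), condition (iii) says that $\alpha<\alpha_*$. Here $\alpha_*=\infty$ if $m=0$, and otherwise $2\tau\alpha_*$ is the larger root of

$$\Pi(a)=(a-1/m)^2-ta\,(a-\chi/N). \tag{2}$$

For example, on a torus a solution exists exactly when $t<1$ and $2\alpha\tau m(1-\sqrt t)<1$.

The obstruction (iii) and existence in the full range $\alpha<\alpha_*$ are new already for $k=1$. In that case $\alpha_*$ is always finite. So GIT polystability does not suffice on $\mathbb P^1$, although solutions always persist beyond $\alpha\tau N=1$. By the dimensional reduction of [2], Theorem A also decides the existence of SU(2)-invariant Kähler–Yang–Mills solutions on the associated rank two bundles over $\Sigma\times\mathbb P^1$.

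Our second result holds in every dimension, for every compact group and every Kähler fibre. It removes the hypothesis $H^1(X,\mathbb R)=0$ from [1, Theorem 3.6].

**Theorem B.** *If $(X,E^c,\phi)$ admits a solution of the Kähler–Yang–Mills–Higgs equations with positive coupling constants, then $\operatorname{Lie}\operatorname{Aut}(X,E^c,\phi)$ is reductive.*

### Method

As in [5], we solve the first equation and study a reduced K-energy. Pingali and Yao [7] use the same idea to prove uniqueness for the Kähler–Yang–Mills equations. Both papers rely on geodesics in the space of Kähler metrics. We use instead Chen's twisted continuity path [10], with a monotonicity argument in the style of Bando–Mabuchi [9]. The exact threshold comes from completing a square in the energy, in (14) below.

## 2. The energy

Let $\omega_0$ have area $V$ and constant curvature $K_0=2\pi\chi/V$. The Laplacian $\Delta$, and integrals with no measure indicated, refer to $\omega_0$. The $L^2$ norm $\|\cdot\|$ on 1-forms is conformally invariant.

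Put $\lambda=4\pi N/V$, so that $c=K_0-\alpha\tau\lambda$. Choose $h_0$ with $2iF_{h_0}=\lambda\omega_0$, and set $\Phi_0=|\phi|^2_{h_0}$.

In the strictly polystable case we take $D=m(0+\infty)$ and let $\omega_0$ be the standard round metric. Then $\Phi_0$ is a multiple of $|z|^N/(1+|z|^2)^N$. It is invariant under rotations about the axis and under the antipodal map.

Let $\mathcal P$ be the convex set of smooth functions $\rho>0$ with $\int\rho=V$. Define $v=v_\rho$ by $\Delta v=\rho-1$ and $\int v=0$. Write $\omega=\rho\omega_0$, $h=e^fh_0$ and $\Phi=e^f\Phi_0$. The first equation in (1) becomes

$$\Delta f+\lambda=(\tau-\Phi)\rho. \tag{3}$$

Integration gives $\int\Phi\rho=(\tau-\lambda)V$, so (i) is necessary. **We assume (i) from now on.**

For $u=f-\tau v$, equation (3) reads $\Delta u+(\Phi_0\rho e^{\tau v})e^u=\tau-\lambda$. The coefficient of $e^u$ is non-negative and not identically zero, and the right side is a positive constant. By Kazdan–Warner [11], there is therefore a unique smooth solution $f=f_\rho$. Since $\Delta+\Phi\rho$ is invertible, $f_\rho$ depends smoothly on $\rho$ in Hölder spaces, with a gain of two derivatives.

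For $f=f_\rho$, holomorphicity of $\phi$ and the Bochner formula give, in the metric $\omega$,

$$\Delta_\omega\Phi=\Phi(\tau-\Phi)-2|\nabla\phi|^2,\qquad |d\Phi|^2\le2\Phi|\nabla\phi|^2. \tag{4}$$

The maximum principle then gives $0\le\Phi\le\tau$.

Let $H(\rho)=\int\rho\log\rho\ge0$, and define

$$\mathcal E_\alpha(\rho,f)=H(\rho)-c\|dv\|^2+\alpha\Big(\|df\|^2+2\lambda\int f+2\int(\Phi-\tau f)\rho\Big).$$

This is convex in $f$, with Euler–Lagrange equation (3). Hence

$$\mathcal K_\alpha(\rho):=\mathcal E_\alpha(\rho,f_\rho)=\min_f\mathcal E_\alpha(\rho,f).$$

Since $f_\rho$ does not depend on $\alpha$, **the functional $\mathcal K_\alpha$ is affine in $\alpha$**. At $\alpha=0$ it is $\mathcal K_0=H-K_0\|dv\|^2$.

### Entropy inequalities

Jensen's inequality gives

$$\int\psi\rho\le H(\rho)+V\log\Big(V^{-1}\int e^\psi\Big). \tag{5}$$

The Moser–Trudinger inequality [12, 13] states that $\log\int e^\psi\le\frac1{16\pi}\|d\psi\|^2+C$ when $\int\psi=0$. For *even* functions on the round sphere, meaning those invariant under the antipodal map, $16\pi$ can be replaced by $32\pi$ [12]. Taking $\psi=8\pi v/V$, respectively $\psi=16\pi v/V$, in (5) gives

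$$H\ge\tfrac{4\pi}V\|dv\|^2-C,\qquad\text{and}\qquad H\ge\tfrac{8\pi}V\|dv\|^2-C\ \text{ for even }\rho. \tag{6}$$

Since $K_0\le4\pi/V$, it follows that

$$\mathcal K_0\ge-C,\qquad\text{and}\qquad\mathcal K_0\ge\tfrac12H-C\ \text{ for even }\rho. \tag{7}$$

### Twisted functionals

For $\sigma\in\mathcal P$ let $J_\sigma(\rho)=\|d(v_\rho-v_\sigma)\|^2$. We consider

$$F=\mathcal K_\alpha+s_1J_{\sigma_1}+s_2J_{\sigma_2},\qquad s_i\ge0,\qquad \bar s=s_1+s_2.$$

A density $\rho\in\mathcal P$ is critical for $F$ exactly when, with $f=f_\rho$,

$$\log\rho+2\alpha(\Phi-\tau f)-2cv+\theta=\text{const}, \tag{8}$$

where $\theta=2\sum s_i(v-v_{\sigma_i})$. Apply $\frac1{2\rho}\Delta$, and use (3) together with $\rho S_\omega=K_0+\frac12\Delta\log\rho$. This shows that (8) is equivalent to

$$S_\omega+\alpha(\Delta_\omega+\tau)(\Phi-\tau)=c-\bar s+\nu,\qquad \nu=\sum s_i\sigma_i/\rho.$$

In particular, the critical points of $\mathcal K_\alpha$ are exactly the solutions of (1). By (4), the last equation can be written as

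$$S_\omega+\bar s-c=\nu+\alpha(\tau-\Phi)^2+2\alpha|\nabla\phi|^2. \tag{9}$$

At any $\rho\in\mathcal P$, vary $\rho$ linearly in the direction $\Delta w$, and let $q$ be the derivative of $f_\rho$. Since $\partial_f\mathcal E_\alpha=0$ at $f_\rho$, the second derivative of $F$ is

$$Q(w)=\int\Big[(\Delta_\omega w)^2+2(\bar s-c)|dw|^2+2\alpha\big(|dq|^2+\Phi q^2+2(\Phi-\tau)q\,\Delta_\omega w\big)\Big]\omega. \tag{10}$$

Call a critical point *nondegenerate* if $Q(w)>0$ for all non-constant $w$. The next lemma is a twisted form of the moment-map positivity used in [3].

**Lemma 1.** *At a critical point, $Q\ge0$. If $Q(w)=0$, then the $\omega$-gradient $X$ of $w$ is holomorphic and vanishes on the support of $D$. A critical point can be degenerate only if $\bar s=0$, $g=0$, and either $2m>N$ or $\phi$ is strictly polystable.*

*Proof.* Let $\nabla^2_0w$ be the trace-free Hessian. Bochner's formula on a surface gives
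$$\int(\Delta_\omega w)^2\omega=2\int\big(|\nabla_0^2w|^2+S_\omega|dw|^2\big)\omega.$$
Insert this and (9) into (10), and integrate the last term of (10) by parts. Holomorphicity of $\phi$ gives $2|\nabla_X\phi|^2=|X|^2|\nabla\phi|^2$, and we obtain

$$\tfrac12Q(w)=\int\Big[|\nabla^2_0w|^2+\nu|dw|^2+\alpha|dq-(\tau-\Phi)dw|^2+\alpha|q\phi+2\nabla_X\phi|^2\Big]\omega.$$

Suppose $Q(w)=0$ and $X\not\equiv0$. Then $\bar s=0$, the field $X$ is holomorphic, and $\nabla_X\phi=-\frac q2\phi$. A gradient field has a zero, so $g=0$.

The meromorphic functions $\phi_i/\phi_j$ are annihilated by $X$, so they are constant. Thus $\deg D=N$. If $X$ were non-zero at a point of $D$, then $\nabla_X\phi$ would vanish there to lower order than $\phi$, which is impossible. So $D$ is supported on the zeros of $X$, of which there are at most two. Hence $2m>N$ or $\phi$ is strictly polystable. ∎

**Lemma 2.** *If $\bar s\ge\hat s:=|c|+16\alpha\tau^2$, then $F$ is convex along line segments in $\mathcal P$.*

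*Proof.* Put $B^2=\int(|dq|^2+\Phi q^2)\omega$ and $Y=\|q\,d\Phi\|$. By (4) and $\Phi\le\tau$,
$$|d\Phi|^2\le\tau^2\Phi-\tau\Delta_\omega\Phi.$$
Multiplying by $q^2$ and integrating gives $Y^2\le\tau^2B^2+2\tau BY$. Hence $Y\le3\tau B$, and so $\|d((\Phi-\tau)q)\|\le4\tau B$. Now (10) yields
$$\tfrac12Q(w)\ge(\bar s-c)\|dw\|^2+\alpha\big(B^2-8\tau B\|dw\|\big)\ge(\bar s-c-16\alpha\tau^2)\|dw\|^2\geq 0.\qquad∎$$

## 3. Compactness and continuation

**Lemma 3.** *Fix $\alpha$. Let $\rho_j\in\mathcal P$ satisfy (8) with arbitrary smooth functions $\theta_j$ of mean zero. Suppose $\|dv_j\|$ and $\|d\theta_j\|$ are bounded.*

(a) *If $\theta_j=2\sum_i s_{i,j}(v_j-v_{\sigma_i})$ with fixed $\sigma_i$ and bounded $s_{i,j}$, then a subsequence of $\rho_j$ converges smoothly in $\mathcal P$.*

(b) *If $\|d\theta_j\|\to0$, then along a subsequence $v_j\to v_\rho$ in $C^1$, where $\rho\in\mathcal P$ is a critical point of $\mathcal K_\alpha$.*

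*Proof.* We drop the index $j$. Let $G$ be the mean-zero Green function of $\Delta$, and choose $C_0\geq0$ with $G+C_0\ge0$. The function $\mu=(\tau-\Phi)\rho$ satisfies $0\le\mu\le\tau\rho$. By (3),
$$\|df\|^2=\iint G\,\mu\otimes\mu\le\tau^2\iint(G+C_0)\,\rho\otimes\rho=\tau^2\big(\|dv\|^2+C_0V^2\big).$$

Let $\bar f$ be the mean of $f$. Write (8) as
$$\log\rho=\psi-2\alpha\Phi+\kappa,\qquad\psi=2\alpha\tau(f-\bar f)+2cv-\theta,$$
with $\kappa$ constant. The function $\psi$ has mean zero and bounded Dirichlet energy. So $V\le\int e^{p\psi}\le C_p$ for every $p\geq1$, by Jensen and Moser–Trudinger. Since $0\le\Phi\le\tau$ and $\int\rho=V$, the constant $\kappa$ is bounded. Hence $\rho$ is bounded in every $L^p$, and $v$ and $f-\bar f$ are bounded in every $W^{2,p}$, for $p<\infty$.

Next, $\int\log\rho$ is bounded and $\log\Phi_0\in L^1$. Jensen's inequality therefore bounds $\int\Phi_0\rho$ below by a positive constant. This integral is also at most $V\max\Phi_0$. The identity $\int\Phi\rho=(\tau-\lambda)V$ now bounds $\bar f$.

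In case (a), $\log\rho$ is therefore bounded in $C^1$. Schauder estimates for (3) and for $\Delta v=\rho-1$, alternated with (8), bound all its derivatives.

In case (b), pass to a subsequence along which $v_j$ and $f_j$ converge in $C^1$, $\kappa_j$ converges, and $\theta_j\to0$ almost everywhere. Then $\rho_j$ converges almost everywhere to a positive $C^1$ function $\rho$. The $L^4$ bound gives convergence in $L^2$. The limit satisfies $\Delta v=\rho-1$, equation (3), and equation (8) with $\theta=0$. It is smooth by the same bootstrap. ∎

**Persistence.** Regard the left side of (8) as a map from mean-zero functions $v\in C^{2,1/2}$ with $1+\Delta v>0$ to $C^{0,1/2}/\mathbb R$. Its linearization $\mathcal L$ is the isomorphism $w\mapsto[\Delta w/\rho]$ plus a compact operator. Elements of its kernel are smooth, and $\int(\mathcal Lw)\Delta w=Q(w)$. Thus $\mathcal L$ is invertible at a nondegenerate critical point. Such a point therefore persists, smoothly and locally uniquely, when $\alpha$ and the $s_i$ vary. The nearby solutions are smooth by the bootstrap above.

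**Continuation.** Let $F_s=\mathcal K_\alpha+s_1J_{\sigma_1}+sJ_\sigma$. Suppose $\rho_s$ is a branch of critical points along which $\|dv\|$ is bounded. Then the branch extends across any finite endpoint $s>0$. Indeed, Lemma 3(a) gives a subsequential limit, which is nondegenerate by Lemma 1. By local uniqueness, the branch through this limit agrees with $\rho_s$.

Along any such branch,

$$\frac d{ds}F_s(\rho_s)=J_\sigma(\rho_s)\ge0,\qquad\frac d{ds}J_\sigma(\rho_s)=-Q(\dot v)\le0. \tag{11}$$

The first identity holds because $\rho_s$ is critical. For the second, differentiate (8) to get $\mathcal L\dot v+2(v-v_\sigma)=\text{const}$, and pair this with $\Delta\dot v$.

## 4. Solutions and the energy

**Proposition 4.** *Let $\rho_*$ be a critical point of $\mathcal K_\alpha$.*

(a) *It minimizes $\mathcal K_\alpha$ on $\mathcal P$.*

(b) *If it is nondegenerate, then it is the only critical point, and $\|dv_\rho\|$ is bounded on every sublevel set of $\mathcal K_\alpha$.*

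*Proof.* Fix $\sigma\in\mathcal P$, and set $F_s=\mathcal K_\alpha+\epsilon J_{\rho_*}+sJ_\sigma$. Take $\epsilon>0$ for (a) and $\epsilon=0$ for (b). In both cases $\rho_*$ is a nondegenerate critical point of $F_0$, so a branch $\rho_s$ starts there.

By (11), $J_\sigma(\rho_s)$ is non-increasing. So $\|dv\|$ is bounded and the branch reaches $s=\hat s$. By Lemma 2, $\rho_{\hat s}$ minimizes $F_{\hat s}$. For $0\le s\le\hat s$, (11) now gives

$$\mathcal K_\alpha(\rho_*)\le F_s(\rho_s)\le F_{\hat s}(\rho_{\hat s})\le F_{\hat s}(\sigma)=\mathcal K_\alpha(\sigma)+\epsilon J_{\rho_*}(\sigma). \tag{12}$$

Letting $\epsilon\to0$ proves (a).

In case (b), the first inequality in (12) is strict when $s>0$ and $\sigma\ne\rho_*$. So $\rho_*$ is the only minimizer, and by (a) it is the only critical point. Moreover, (12) and (a) give

$$sJ_\sigma(\rho_s)\le\mathcal K_\alpha(\sigma)-\mathcal K_\alpha(\rho_*)\qquad(0\le s\le\hat s). \tag{13}$$

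Suppose that $\mathcal K_\alpha(\sigma_j)\le\mathcal K_\alpha(\rho_*)+C$ and $\|dv_{\sigma_j}\|\to\infty$. By (13), the endpoint of the branch for $\sigma_j$ has $J_{\sigma_j}\le C/\hat s$. For large $j$ this endpoint therefore has $J_{\rho_*}>1$. So the branch contains a point $\rho_j$, at some parameter $s_j$, with $J_{\rho_*}(\rho_j)=1$.

Then $J_{\sigma_j}(\rho_j)\to\infty$. By (13), $s_j\to0$, and
$$\|d\theta_j\|^2=4s_j^2J_{\sigma_j}(\rho_j)\le4Cs_j\to0.$$
Lemma 3(b) now gives a critical point of $\mathcal K_\alpha$ with $J_{\rho_*}=1$. This contradicts uniqueness. ∎

Let $\mathcal P'$ be the set of even densities in the strictly polystable case, and let $\mathcal P'=\mathcal P$ otherwise.

**Proposition 5.** *If $\mathcal K_\alpha\ge\delta H-C$ on $\mathcal P'$ for some $\delta>0$, then (1) has a solution.*

*Proof.* Let $u=\Phi-\tau f$, evaluated at $\rho=1$. For large $s_0$, the function $\sigma=1+(\alpha/s_0)\Delta u$ lies in $\mathcal P'$. Put $F_s=\mathcal K_\alpha+sJ_\sigma$. By (8), $\rho=1$ is a critical point of $F_{s_0}$.

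Follow its branch as $s$ decreases. In the strictly polystable case the equation is invariant under the antipodal map, so the branch stays in $\mathcal P'$ by local uniqueness. By (11),
$$\mathcal K_\alpha(\rho_s)\le F_s(\rho_s)\le F_{s_0}(1).$$
Thus $H$ is bounded along the branch, and so is $\|dv\|$ by (6). The branch therefore exists on $(0,s_0]$. As $s\to0$, Lemma 3(a) gives a critical point of $\mathcal K_\alpha$. ∎

## 5. Proof of Theorem A

When $c<0$, define
$$\gamma=\sqrt{-c/\alpha},\qquad b=2\alpha(\tau-\gamma).$$
Since $\int\langle df,dv\rangle=\int f\rho-\int f$, for every $f$ we have

$$\mathcal E_\alpha(\rho,f)=H(\rho)+\alpha\|d(f-\gamma v)\|^2-2\alpha(\gamma-\lambda)\int f+\int(2\alpha\Phi-bf)\rho. \tag{14}$$

**Lemma 6.** *Assume (ii) and $m\ge1$. Then $2\tau\alpha_*>1/m$, and (iii) is equivalent to $\alpha<\alpha_*$. For $2\alpha\tau>1/m$ we have $c<0$, and $bm-1$ has the sign of $\alpha-\alpha_*$. At $\alpha=\alpha_*$ we have $\gamma\ge\lambda$, with equality exactly in the strictly polystable case.*

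*Proof.* The polynomial $\Pi$ in (2) has leading coefficient $1-t>0$. In the stable case $\Pi(1/m)<0$. In the strictly polystable case $\Pi(a)=(a-1/m)((1-t)a-1/m)$. In both cases $\Pi$ has exactly one root in $(1/m,\infty)$, where it changes sign from negative to positive.

Put $a=2\alpha\tau$. The displayed inequality in (iii) is $\Pi(a)<0$, which proves the first statement. For $a>1/m$ we have $-4\alpha c=ta(a-\chi/N)>0$, and hence
$$\Pi(a)=(a-1/m)^2-(2\alpha\gamma)^2=(b-1/m)(a-1/m+2\alpha\gamma).$$
This proves the second statement.

At $\alpha_*$ we have $2\alpha\gamma=a-1/m$, so
$$(2\alpha\gamma)^2=ta(a-\chi/N)\ge ta(a-1/m)=(2\alpha\lambda)(2\alpha\gamma).$$
Equality holds exactly when $\chi m=N$. ∎

### 5.1 Sufficiency and uniqueness

Assume (ii) and $\alpha<\alpha_*$. We verify the hypothesis of Proposition 5.

Consider any coupling constant $\alpha'$ for which $c<0$, $\gamma\ge\lambda$ and $b\ge0$. The bound $\Phi\le\tau$ says that $f_\rho\le\log\tau-\log\Phi_0$. Since $\log\Phi_0\in L^1$, (14) gives
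$$\mathcal K_{\alpha'}\ge H+b\int\rho\log\Phi_0-C.$$
If $\xi>0$ and $\xi m<1$, then $\Phi_0^{-\xi}$ is integrable. Applying (5) with $\psi=-\xi\log\Phi_0$ yields

$$\mathcal K_{\alpha'}\ge(1-b/\xi)H-C_\xi. \tag{15}$$

Since the energy is affine in the coupling constant, we also have

$$\mathcal K_\alpha=(1-\alpha/\alpha')\,\mathcal K_0+(\alpha/\alpha')\,\mathcal K_{\alpha'}. \tag{16}$$

*Stable case, $m\ge1$.* Take $\alpha'\in(\alpha,\alpha_*)$ close to $\alpha_*$. By Lemma 6, at $\alpha'$ we have $\gamma>\lambda$ and $0<b<1/m$. Choose $\xi\in(b,1/m)$. Then (7), (15) and (16) give $\mathcal K_\alpha\ge\delta H-C$ with $\delta>0$.

*Case $m=0$.* As $\alpha'\to\infty$, we have $\gamma\to\sqrt{\tau\lambda}\in(\lambda,\tau)$. Take $\alpha'>\alpha$ large and any $\xi>b$, and conclude in the same way.

*Strictly polystable case.* Take $\alpha'=\alpha_*$, where $\gamma=\lambda$ and $b=1/m$. By (15), $\mathcal K_{\alpha_*}\ge-\epsilon H-C_\epsilon$ for every $\epsilon>0$. For small $\epsilon$, (16) and the second inequality in (7) give $\mathcal K_\alpha\ge\delta H-C$ on $\mathcal P'$.

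In each case Proposition 5 provides a solution. Uniqueness in the stable case follows from Lemma 1 and Proposition 4(b).

### 5.2 Concentrating metrics

If $m=0$, conditions (ii) and (iii) hold automatically. So assume $m\geq1$, and let $r$ be the $\omega_0$-distance to a point of $D$ of multiplicity $m$. Then $\Phi_0\le Cr^{2m}$.

Choose smooth functions $\eta_\epsilon$ supported in $\{r\le\epsilon\}$, with $0\le\eta_\epsilon\le C\epsilon^{-2}$ and $\int\eta_\epsilon=1$. For $0<M\le V$ put
$$\rho_\epsilon=1+(1-\epsilon)M(\eta_\epsilon-1/V)\in\mathcal P,\qquad T=\log(1/\epsilon).$$
The Green function satisfies $G(x,y)=-\frac1{2\pi}\log\operatorname{dist}(x,y)+O(1)$. Hence, uniformly as $\epsilon\to0$,

$$v=-\frac M{2\pi}\log(r+\epsilon)+O(1),\qquad\|dv\|^2=\int v\rho_\epsilon=\frac{M^2}{2\pi}T+O(1). \tag{17}$$

Outside $\{r\le\epsilon\}$ we have $\rho_\epsilon\le1$. Inside, $\log\rho_\epsilon\le2T+O(1)$ and the mass is at most $M+O(\epsilon^2)$. Therefore

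$$H(\rho_\epsilon)\le2MT+O(1). \tag{18}$$

### 5.3 Necessity of (ii)

Suppose (ii) fails. Then $g=0$, $2m\ge N$, and $\phi$ is not strictly polystable. Take $M=V$ and the test function $f=\lambda v-2(N-m)T$. By (17),
$$\Phi\le Cr^{2m}(r+\epsilon)^{-2N}\epsilon^{2(N-m)}\le C.$$
Substituting into the definition of $\mathcal E_\alpha$ and using (17) and (18), we get
$$
\begin{aligned}
\mathcal K_\alpha(\rho_\epsilon)&\le H-\big(K_0+\alpha\lambda(\tau-\lambda)\big)\|dv\|^2+4\alpha(\tau-\lambda)V(N-m)T+O(1)\\
&\le2\alpha(\tau-\lambda)V(N-2m)T+O(1).
\end{aligned}
$$

If $2m>N$, then $\mathcal K_\alpha$ is unbounded below. By Proposition 4(a) there is no solution.

If $2m=N$, then $\mathcal K_\alpha(\rho_\epsilon)$ is bounded above while $\|dv\|\to\infty$. Any solution would be nondegenerate by Lemma 1, and this contradicts Proposition 4(b).

### 5.4 Necessity of (iii)

Assume (ii). We must exclude $\alpha\ge\alpha_*$.

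**The case $\alpha>\alpha_*$.** Set
$$M=\frac{4\pi m}\gamma=V\,\frac mN\,\frac\lambda\gamma.$$
At $\alpha_*$ we have $M<V$, because either $\gamma>\lambda$, or $\gamma=\lambda$ and $m=N/2$. So for $\alpha$ slightly larger than $\alpha_*$, we have $M<V$ and $bm>1$.

Take $f=\gamma v$. Then $\int f=0$ and $\Phi\le Cr^{2m}(r+\epsilon)^{-2m}\le C$. By (14), (17) and (18),
$$\mathcal K_\alpha(\rho_\epsilon)\le H-b\gamma\|dv\|^2+O(1)\le2M(1-bm)T+O(1)\longrightarrow-\infty.$$
Since $\mathcal K_0$ is bounded below, (16) shows that $\mathcal K_{\alpha'}$ is also unbounded below for every $\alpha'>\alpha$. By Proposition 4(a), no solution exists for any coupling constant greater than $\alpha_*$.

**The case $\alpha=\alpha_*$, $\phi$ stable.** A solution would be nondegenerate by Lemma 1. It would then persist for slightly larger $\alpha$, which we have just excluded.

**The case $\alpha=\alpha_*$, $\phi$ strictly polystable.** Let $\rho$ be a solution. We first show that it is rotationally symmetric.

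Let $R$ generate the rotations fixing $0$ and $\infty$. Rotating $\rho$ gives a family of solutions, so $w=Rv$ satisfies $Q(w)=0$. By Lemma 1, its gradient $X$ lies in the Lie algebra of $\mathbb C^*$. Taking Lie derivatives,
$$L_R\,\omega=(\Delta w)\omega_0=-L_X\,\omega.$$
Thus $R+X$ is a Killing field of $\omega$. Its flow is relatively compact in $\mathbb C^*$, so $X$ is a real multiple of $R$. A gradient field has no non-constant closed orbits, so $X=0$. Hence $R\rho=\Delta w=0$. By uniqueness, $f_\rho$ is rotationally symmetric too.

The metric therefore has the form $dx^2/\Theta+\Theta\,d\vartheta^2$ for $0\le x\le\ell=V/2\pi$. Here $\Theta(0)=0$, $\Theta'(0)=2$, and $\Theta>0$ on $(0,\ell)$. In these coordinates $S_\omega=-\Theta''/2$, and $\Delta_\omega u=-(\Theta u')'$ for functions of $x$.

Put $y=\frac12\Theta\,(\log\Phi)'$, so that $y(0)=m$. The $\phi_j$ are proportional to each other, so the vortex equation reads $\Delta_\omega\log\Phi=\tau-\Phi$ on $(0,\ell)$. That is, $2y'=\Phi-\tau$. The second equation in (1) then becomes
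$$(\Theta/2+2\alpha y^2)''=-c=\alpha\gamma^2.$$
At $x=0$, the function $\Theta/2+2\alpha y^2$ has value $2\alpha m^2$ and derivative $1-2\alpha\tau m$. Hence
$$\tfrac12\Theta+2\alpha y^2=\tfrac\alpha2(\gamma x-2m)^2+(1-bm)x.$$
At $\alpha_*$ we have $bm=1$ and $\gamma=\lambda$. The right side then vanishes at $x=2m/\lambda=\ell/2$, which contradicts $\Theta(\ell/2)>0$.

This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

In this section we use the notation of [1, §3] and adapt the Donaldson–Wang argument given there. A solution means an integrable triple $(J,A,\phi)$ at which the moment map $\mu$ of [1, (3.3)] vanishes. Let $E\subset E^c$ be the corresponding reduction to the compact group $G$, and let $I$ be the complex structure of $E^c$.

Let $\mathfrak s$ be the Lie algebra of $G$-invariant vector fields on $E$ that cover symplectic vector fields. Let $\mathfrak h\subset\mathfrak s$ consist of those covering Hamiltonian vector fields. Extend these fields $G^c$-invariantly to $E^c$, and write $Y_\zeta$ for the infinitesimal action of $\zeta$ at the solution. We use two facts from [1, §§3.1, 3.3].

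* For positive coupling constants, the space of triples has a Kähler structure $(\Omega,\mathbf I)$, and $\mu$ is a moment map for $\mathfrak h$.
* Since $I$ is integrable and $\phi$ is holomorphic, $Y_{I\zeta}=\mathbf IY_\zeta$. A $G^c$-invariant field $y$ lies in $\mathfrak a=\operatorname{Lie}\operatorname{Aut}(X,E^c,\phi)$ exactly when $Y_y=0$.

Let $y\in\mathfrak a$. It covers a real holomorphic field on $X$, with Hodge decomposition $\eta_1+J\eta_2+\eta_0$. Here $\eta_1$ and $\eta_2$ are Hamiltonian and $\eta_0$ is dual to a harmonic 1-form. Since $J$ preserves harmonic 1-forms, $\eta_0$ is symplectic.

Lift these fields horizontally, and split the vertical part of $y$ using $\mathfrak g^c=\mathfrak g\oplus i\mathfrak g$. This gives $y=\zeta_1+I\zeta_2$, where $\zeta_1\in\mathfrak s$ covers $\eta_1+\eta_0$ and $\zeta_2\in\mathfrak h$ covers $\eta_2$.

The equations are invariant under every automorphism of $E$ covering a symplectomorphism. So the flow of $\zeta_1$ preserves $\mu^{-1}(0)$, even though $\zeta_1$ need not lie in $\mathfrak h$. Hence
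$$\Omega(Y_{\zeta_2},Y_{\zeta_1})=d\langle\mu,\zeta_2\rangle(Y_{\zeta_1})=0.$$
It follows that
$$0=\|Y_y\|^2=\|Y_{\zeta_1}+\mathbf IY_{\zeta_2}\|^2=\|Y_{\zeta_1}\|^2+\|Y_{\zeta_2}\|^2.$$

Thus $\mathfrak a=\mathfrak k+I\mathfrak k$, where $\mathfrak k=\{\zeta\in\mathfrak s:Y_\zeta=0\}$. The elements of $\mathfrak k$ are Killing fields for the connection metric on the compact manifold $E$. So $\mathfrak k$ is finite-dimensional and has an invariant inner product, and is therefore reductive. The algebra $\mathfrak a$ is a quotient of $\mathfrak k\otimes\mathbb C$, so it is reductive as well. ∎
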